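# Anisotropic curvature flow with Green–Kubo mobility from the Langevin dynamics of continuous spins with Kac interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Langevin dynamics of real-valued lattice spins, for instance of $\phi^4$ type, coupled by an anisotropic ferromagnetic Kac potential. We also study its mean-field limit, a spatially extended McKean–Vlasov equation. Neither model gives a closed evolution equation for the magnetization. We prove that, at phase coexistence and on the diffusive scale, both models first separate into two phases and then follow an anisotropic mean curvature flow, for all times and past singularities. The velocity is the first variation of the surface free energy multiplied by a mobility of Green–Kubo type. No spin-flip symmetry is assumed. For $N^d$ spins in the unit torus, the interaction range may be as small as $N^{-a}$, for any $a<d/(d+2)$.

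## 1. Introduction

Deriving the motion of phase boundaries from the stochastic dynamics of spins is a basic problem of nonequilibrium statistical mechanics. For a nonconserved order parameter, Spohn [S] predicted that the normal velocity is the first variation of the surface free energy multiplied by a mobility of Green–Kubo type. For Kac interactions this has been confirmed in the case of Ising spins. The present paper deals with the other standard model, the Langevin (Ginzburg–Landau) dynamics of real-valued spins.

Let $d\ge2$, let $\Lambda_N$ be the lattice of mesh $1/N$ in $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $\varepsilon>0$ be the range of the interaction. We put $\gamma=(\varepsilon N)^{-1}$, so that each spin interacts with about $\gamma^{-d}$ others. On the diffusive time scale, the spins $\theta_t(x)$, $x\in\Lambda_N$, solve

$$
(S^N)\quad\begin{cases}
d\theta_t(x)=\varepsilon^{-2}\big[H_t(x)-\psi'(\theta_t(x))\big]dt+\sqrt2\,\varepsilon^{-1}dB_t(x),\\[3pt]
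H_t(x)=\varepsilon b+\sum_{i\in\mathbb Z^d}\gamma^dJ(\gamma i)\,\theta_t(x+i/N).
\end{cases}
$$

Here the $B(x)$ are independent Brownian motions, $\psi$ is the single-site potential, $J$ is the Kac potential, and $\varepsilon b$, with $b\in\mathbb R$, is a weak external field. The temperature is absorbed in $\psi$ and $J$. Letting $N\to\infty$ at fixed $\varepsilon$ leads to a McKean–Vlasov problem for the law $\rho(x,t,d\theta)$ of the spin at $x$:

$$
(P^\varepsilon)\quad\begin{cases}
\varepsilon^2\partial_t\rho=\partial_\theta\big[\partial_\theta\rho+(\psi'(\theta)-h)\rho\big],\qquad \rho(x,0)=\rho_0(x),\\[3pt]
h(x,t)=\varepsilon b+\int J(y)\,m(x+\varepsilon y,t)\,dy,\qquad m=\int\theta\,d\rho .
\end{cases}
$$

In contrast with the Ising case, the unknown at each point is infinite dimensional, and the magnetization $m$ depends on the whole history of the field $h$. Our aim is to prove that both $(S^N)$ and $(P^\varepsilon)$ develop an interface moving by

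$$
(P^0)\qquad V_n=\mu(n)\big[-\operatorname{div}D\sigma(n)+(m_+-m_-)\,b\big].
$$

Here $m_\pm$ are the magnetizations of the two phases, $n$ is the unit normal exterior to the plus phase, $\sigma$ is the surface tension and $\mu$ is the mobility. The same mobility multiplies the curvature and the external field, which is the Einstein relation for interfaces.

For $k\in\mathbb R$, let $\pi_k$ be the probability measure proportional to $e^{k\theta-\psi(\theta)}d\theta$, and let $g(k)$ be its mean. The function $g$ is smooth and $g'>0$. We make the following assumptions.

* **(A1)** $\psi$ is a polynomial of even degree at least four with positive leading coefficient.
* **(A2)** $J$ is smooth, even, nonnegative and supported in the open unit ball, and $J(0)>0$. We set $\beta=\int J$.
* **(A3)** The function $\beta g(k)-k$ has exactly three zeros $h_-<h_*<h_+$, and
$$
\beta g'(h_\pm)<1<\beta g'(h_*),\qquad \int_{h_-}^{h_+}(\beta g(k)-k)\,dk=0 .
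$$
We set $m_\pm=g(h_\pm)$.

**Remark 1.1.** For $\psi=\lambda\theta^4+\lambda'\theta^2$ with $\lambda>0$, the function $g$ is odd, and it is strictly concave on $(0,\infty)$ by the GHS inequality [EMN] and analyticity. So (A3) holds exactly when $\beta g'(0)>1$, that is, in the whole mean-field coexistence region. In general $\psi$ need not be even.

We now define the coefficients of $(P^0)$. For $p\in\mathbb R^d\setminus\{0\}$, let $\Phi(\cdot,p)$ be the increasing solution of

$$
\Phi(z,p)=\int J(y)\,g\big(\Phi(z+p\cdot y,p)\big)\,dy,\qquad \Phi(\pm\infty,p)=h_\pm,\qquad\Phi(0,p)=h_*, \tag{1.1}
$$

and let $M=g(\Phi)$. Let $W$ be the mean-field free energy density, given by $W'(m)=g^{-1}(m)-\beta m$ and $W(m_\pm)=0$. The surface tension is the excess free energy of a flat interface,

$$
\sigma(p)=\int_{\mathbb R}\Big[\frac14\int J(y)\big(M(z+p\cdot y,p)-M(z,p)\big)^2dy+W(M(z,p))\Big]dz. \tag{1.2}
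$$

The mobility is defined by

$$
\frac1{\mu(p)}=\int_{\mathbb R}\tau(\Phi(z,p))\,\Phi_z(z,p)^2\,dz,\qquad \tau(k)=\int_0^\infty\operatorname{Cov}(\theta_0,\theta_s)\,ds, \tag{1.3}
$$

where $\theta$ is the stationary solution of $d\theta=(k-\psi'(\theta))ds+\sqrt2\,dB$. The level set form of $(P^0)$ is

$$
u_t=F(\nabla u,D^2u),\qquad F(p,X):=\mu(p)\big[\operatorname{tr}(D^2\sigma(p)X)+(m_+-m_-)b\big]. \tag{1.4}
$$

The initial data need not have a transition layer, nor be in local equilibrium. We say that a probability measure is *attracted by $h_\pm$* if the spatially constant solution of $(P^1)$ with $b=0$ and this initial law has a field $\bar h(s)$ tending to $h_\pm$ as $s\to\infty$.

* **(A4)** The map $x\mapsto\rho_0(x)$ is Borel, and $\sup_x\int|\theta|^q\rho_0(x,d\theta)<\infty$ for every $q$. There is $u_0\in C(\mathbb T^d)$ such that, whenever $\pm u_0(x)>0$, the map $\rho_0$ is weakly continuous at $x$ and $\rho_0(x)$ is attracted by $h_\pm$.

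For example, $\rho_0(x)=\pi_{h_*+u_0(x)}$ satisfies (A4) for any continuous $u_0$; see Remark 5.3. Let $u$ be the viscosity solution of (1.4) with initial datum $u_0$, and set

$$
Q^\pm=\{(x,t):t>0,\ \pm u(x,t)>0\}.
$$

We write $\mathbf d_1$ for the $1$-Wasserstein distance.

**Theorem 1.2 (Generation and motion of the interface).** *Assume (A1)–(A4), and let $E$ be a compact subset of $Q^\pm$.*

*(i) As $\varepsilon\to0$, the solution of $(P^\varepsilon)$ satisfies, uniformly on $E$,*
$$
h^\varepsilon=h_\pm+O(\varepsilon),\qquad \mathbf d_1\big(\rho^\varepsilon(x,t),\pi_{h_\pm}\big)=O(\varepsilon).
$$

*(ii) Let $a<d/(d+2)$, and let $\varepsilon=\varepsilon_N\to0$ with $\varepsilon_N\ge N^{-a}$. Let the initial spins of $(S^N)$ have laws $\rho_0(x)$ and be independent of each other and of the noise. Then there is $C$ such that, for every $q$,*
$$
\mathbb P\Big(|H_t(x)-h_\pm|\le C\varepsilon\ \text{ for all }(x,t)\in E\text{ with }x\in\Lambda_N\Big)\ge1-O(N^{-q}).
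$$

Thus the local average of the spins tends to $m_\pm$ in $Q^\pm$. If $\{u=0\}$ has measure zero, this describes the limit almost everywhere.

**Corollary 1.3 (Local equilibrium).** *In the setting of (ii), fix $j\ge1$. Let $x_1^N,\dots,x_j^N$ be distinct sites, and let $t_N$ be times with $(x_i^N,t_N)\in E$ for all $i$. Then the law of $(\theta_{t_N}(x_i^N))_{i\le j}$ converges to $\pi_{h_\pm}^{\otimes j}$.*

**Remark 1.4.** The condition on $a$ says that the fluctuations of $H$, of order $\gamma^{d/2}$, are small compared with the curvature term, of order $\varepsilon$. We do not claim that this condition is necessary for convergence, and we do not treat interactions of fixed range ($\gamma$ fixed).

The paper is arranged as follows. Section 2 studies the standing waves and the surface tension. Section 3 computes how a single spin lags behind a slowly varying field, and derives $(P^0)$ formally. Section 4 contains two comparison principles, one for fields and one for the spin system. Sections 5 and 6 deal with the generation and with the motion of the interface. The main results are proved in Section 7.

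We close this introduction with a discussion of earlier work. For Ising spins with Glauber dynamics, the Kac limit is a closed equation for $m$. De Masi, Orlandi, Presutti and Triolo [DOPT1, DOPT2] derived smooth mean curvature flow from this equation, and from the spin system on logarithmic scales. Katsoulakis and Souganidis [KS1, KS2] went past singularities, allowed anisotropic kernels, and treated $\varepsilon\gg\gamma^\rho$ for some $\rho>0$. The identification of the coefficients in terms of mobility and surface tension is due to Buttà [Bu] and to Bellettini, Buttà and Presutti [BBP]. Other particle systems and population models are treated in [FMST, HD, HL].

For Langevin dynamics, Funaki and Spohn [FS] derived curvature motion for an effective interface model, in which the interface is a graph from the outset. For continuous bulk spins, Bovier, Ioffe and Müller [BIM] proved the mean-field limit at fixed $\varepsilon$. To our knowledge, the sharp interface limit was open both for $(S^N)$ and for $(P^\varepsilon)$.

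Our proof uses several known techniques. The splitting into an early stage, governed by the spatially homogeneous dynamics, and a later stage of motion follows Chen [C1] and, for anisotropic equations, Alfaro, Garcke, Hilhorst, Matano and Schätzle [AGHMS]. Barriers built on direction-dependent waves appear in [KS2]. The passage from smooth barriers to the level set flow follows Barles and Souganidis [BS].

What is specific to the present setting is that we construct barriers for the *field* and never for the law. This has two benefits. The memory of a spin reduces to the single coefficient $\tau$. Moreover, spins driven by a deterministic field are independent, so that a comparison argument replaces all estimates on the propagation of chaos.

## 2. Standing waves and the anisotropic surface tension

### 2.1 Standing waves

Let $K_p$ be the density of the image of $J\,dy$ under $y\mapsto p\cdot y$. The function $K_p(z)$ is smooth for $p\neq0$, nonnegative, even in $z$ and in $p$, positive near $z=0$, and supported in $|z|\le|p|$. Its integral is $\beta$. The equation in (1.1) reads $\Phi=K_p*g(\Phi)$.

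Let $U\in C^1(\mathbb R)$ satisfy $U'\in L^1$ and $U(\pm\infty)=h_\pm$. Since $K_p$ is even, $\int (K_p*g(U))\,g(U)'=\frac\beta2(m_+^2-m_-^2)$. Therefore

$$
\int\big(K_p*g(U)-U\big)\,g(U)'\,dz=\frac1\beta\int_{h_-}^{h_+}(\beta g(k)-k)\,dk=0. \tag{2.1}
$$

We quote a theorem of Ermentrout and McLeod [EM]; see also [C2]. For a kernel as above and an increasing $g$ with the three nondegenerate zeros described in (A3), there is exactly one pair $(c,U)$, up to translation of $U$, such that $U$ is nondecreasing, $U(\pm\infty)=h_\pm$ and $cU'=K_p*g(U)-U$.

By (2.1) we have $c=0$, so (1.1) has a unique nondecreasing solution. By uniqueness, $\Phi(\lambda z,\lambda p)=\Phi(z,p)=\Phi(z,-p)$ for $\lambda>0$.

Let $\mathcal C$ be the space of continuous functions on $\mathbb R$ with finite limits at $\pm\infty$, and set

$$
L_pv=v-K_p*\big(g'(\Phi(\cdot,p))\,v\big).
$$

**Lemma 2.1.** *The function $\Phi$ is smooth and $\Phi_z>0$. Locally uniformly in $p\ne0$, the functions $\Phi-h_\pm$ and all derivatives of $\Phi$ decay exponentially as $z\to\pm\infty$. Moreover,*
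$$
L_p\mathcal C=\Big\{G\in\mathcal C:\int GM_z\,dz=0\Big\}.
$$

*Proof.* Fix $p$. By the equation, $\Phi$ is smooth in $z$ with bounded derivatives, and $\Phi_z=K_p*M_z$. Hence the zero set of $\Phi_z$ is open as well as closed, so it is empty.

Let $X_\lambda$ be the space of continuous $v$ such that $e^{\lambda|z|}v$ is bounded. Write $g'(\Phi)=\alpha+\alpha_0$, with $\alpha,\alpha_0$ continuous, $\alpha_0$ compactly supported and $0\le\beta\alpha\le\vartheta<1$. For small $\lambda>0$, the operator $Tv=K_p*(\alpha v)$ has norm less than one on $C_b(\mathbb R)$, on $\mathcal C$ and on $X_\lambda$. The operator $T_0v=K_p*(\alpha_0v)$ is compact from $C_b$ to $X_\lambda$. Hence $L_p=I-T-T_0$ is Fredholm of index zero on $\mathcal C$ and on $X_\lambda$.

Every bounded solution of $L_pv=0$ equals $(I-T)^{-1}T_0v$ and so lies in $X_\lambda$. This applies in particular to $\Phi_z$. For any such $v$, the ratio $r=v/\Phi_z$ satisfies

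$$
0=\int g'(\Phi)\,v\,L_pv\,dz=\frac12\iint K_p(z-z')M_z(z)M_z(z')\big(r(z)-r(z')\big)^2dz\,dz' .
$$

All terms are integrable, because $\int r^2M_z\Phi_z=\int g'(\Phi)v^2<\infty$. So $r$ is constant, and $\Phi_z$ spans the kernel. Since $\int M_z\,L_pv=0$ for every bounded $v$, the range is as stated, both in $\mathcal C$ and in $X_\lambda$.

For $q$ near $p$, consider the equations

$$
U-K_q*g(U)-c\,\Phi_z=0,\qquad v(0)=0,\qquad\text{where }U=\Phi(\cdot,p)+v,
$$

with unknown $(v,c)\in X_\lambda\times\mathbb R$. The left-hand sides define a smooth map into $X_\lambda\times\mathbb R$. Its derivative at $(0,0)$ for $q=p$ is $(v,c)\mapsto(L_pv-c\Phi_z,v(0))$, which is invertible. The implicit function theorem gives a solution depending smoothly on $q$.

From $U'=K_q'*g(U)+c\Phi_{zz}$ we see that $U'\to\Phi_z$ in $X_\lambda$ as $q\to p$. Multiplying the equation by $g(U)'$ and using (2.1), we get $c=0$.

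Choose a bounded interval such that, for $z$ outside it and $q$ close to $p$, we have $\beta g'(U)\le\vartheta'<1$ on $[z-|q|,z+|q|]$. On this interval $U'>0$ when $q$ is close enough to $p$. At a negative minimum of $U'$, the identity $U'=K_q*(g'(U)U')$ would give $U'\ge\vartheta'U'$, which is impossible. Hence $U$ is nondecreasing, and $U=\Phi(\cdot,q)$ by uniqueness.

This proves smoothness and decay of the derivatives in $p$. Derivatives involving $z$ are controlled through $\partial_z^j\Phi=K_q^{(j)}*g(\Phi)$. ∎

### 2.2 The surface tension and the level set equation

The functions $\sigma$ and $\mu$ are even and positively homogeneous of degree one. We often omit the argument $p$ of $\Phi$ and $M$.

**Lemma 2.2.** *For every symmetric matrix $X$,*
$$
\operatorname{tr}(D^2\sigma(p)X)=\iint J(y)\,M_z(z)\Big[\tfrac12(Xy\cdot y)M_z+Xy\cdot M_p\Big](z+p\cdot y)\,dy\,dz. \tag{2.2}
$$
*Moreover, $D^2\sigma(p)$ is nonnegative and its kernel is $\mathbb Rp$.*

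*Proof.* We use the involution $\iota(z,y)=(z+p\cdot y,-y)$, which preserves $J\,dy\,dz$. Equation (1.1) is the Euler–Lagrange equation of the functional in (1.2). So only the explicit dependence on $p$ contributes to $D\sigma$. Using $\iota$ and $\int Jy_i\,dy=0$, we find

$$
\partial_i\sigma=\frac12\iint J(y)\,y_i\,M(z+p\cdot y)\,M_z(z)\,dy\,dz .
$$

Differentiate this in $p_j$. In the term containing $M_{zp_j}(z)$, integrate by parts in $z$ and apply $\iota$. The result is

$$
\partial_{ij}\sigma=\iint J(y)M_z(z)\Big[\tfrac12y_iy_jM_z+y_iM_{p_j}\Big](z+p\cdot y)\,dy\,dz,
$$

which gives (2.2).

Now fix $\xi\in\mathbb R^d$ and set

$$
r=\frac{\xi\cdot\Phi_p}{\Phi_z}=\frac{\xi\cdot M_p}{M_z},\qquad \delta r=r(z+p\cdot y)-r(z),\qquad d\mathfrak m=J(y)M_z(z)M_z(z+p\cdot y)\,dy\,dz .
$$

The measure $\mathfrak m$ is finite and $\iota$-invariant, and $\int r^2d\mathfrak m=\int(\xi\cdot M_p)(\xi\cdot\Phi_p)\,dz<\infty$. Differentiating (1.1) in the direction $\xi$ gives

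$$
\int J(y)M_z(z+p\cdot y)\,(\xi\cdot y+\delta r)\,dy=0 .
$$

We multiply by $rM_z$, integrate and apply $\iota$, and obtain $\int\delta r\,(\xi\cdot y+\delta r)\,d\mathfrak m=0$. Then (2.2) and $\iota$ give

$$
\xi\cdot D^2\sigma\,\xi=\frac12\int(\xi\cdot y)(\xi\cdot y+\delta r)\,d\mathfrak m=\frac12\int(\xi\cdot y+\delta r)^2d\mathfrak m\ \ge0.
$$

If this vanishes, then $\xi\cdot y=0$ for all small $y\perp p$, so $\xi\in\mathbb Rp$. Conversely, $D^2\sigma(p)p=0$ by homogeneity. ∎

We shall see in Section 3 that $\tau$ is continuous and positive. Hence $F$ is continuous for $p\neq0$, degenerate elliptic and geometric, it is bounded on bounded sets, and $F(p,X)\to0$ as $(p,X)\to(0,0)$. For such an $F$ the following facts are classical [CGG, GGIS, G].

* Equation (1.4) has a unique continuous periodic viscosity solution for continuous periodic data.
* A continuous nondecreasing function of a solution is again a solution.
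* A bounded periodic upper semicontinuous subsolution stays below a bounded periodic lower semicontinuous supersolution, if it does so at $t=0$.

## 3. The response of one spin and the equation of motion

### 3.1 A spin in a given field

For a continuous deterministic field $h(s)$, consider

$$
d\theta_s=\big(h(s)-\psi'(\theta_s)\big)ds+\sqrt2\,dB_s,\qquad m(s)=\mathbb E\,\theta_s . \tag{3.1}
$$

Let $\theta$ and $\tilde\theta$ be solutions with the same Brownian motion and with fields $h$ and $\tilde h$. Their difference solves an ordinary differential equation. Hence $\theta_0\le\tilde\theta_0$ and $h\le\tilde h$ imply $\theta\le\tilde\theta$. Since $\psi''\ge-C_0$ for some $C_0>0$, we also have

$$
|\theta_s-\tilde\theta_s|\le e^{C_0s}\Big(|\theta_0-\tilde\theta_0|+\int_0^s|h-\tilde h|\Big). \tag{3.2}
$$

If $|h|\le R$, Itô's formula gives $\frac d{ds}\mathbb E\theta^{2j}\le C_{j,R}-\mathbb E\theta^{2j}$. So bounds on the initial moments persist for all time. When all initial moments are finite, it follows that $m$ is Lipschitz and that

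$$
\|\theta_s-\theta_{s'}\|_{L^q}\le C_q|s-s'|^{1/2}\qquad\text{for }|s-s'|\le1. \tag{3.3}
$$

**Lemma 3.1.** *There are $C_1,c_1>0$, depending only on $\psi$, such that any two solutions of (3.1) with the same field satisfy*
$$
\mathbf d_1(\operatorname{Law}\theta_s,\operatorname{Law}\tilde\theta_s)\le C_1e^{-c_1s}\,\mathbf d_1(\operatorname{Law}\theta_0,\operatorname{Law}\tilde\theta_0).
$$

*Proof.* We use the reflection coupling, as in [Eb]. Drive $\tilde\theta$ by $-B$ until it meets $\theta$, and by $B$ afterwards. The field cancels in the difference. By (A1), until the meeting time $Z=|\theta-\tilde\theta|$ has quadratic variation $8\,ds$ and drift at most $-\kappa(Z)$, where $\kappa(z)=cz^3-Cz$ for some $c,C>0$.

Let $V'=\kappa/4$ and

$$
f_0(z)=\frac14\int_0^ze^{V(z')}\int_{z'}^\infty e^{-V(z'')}\,dz''\,dz' .
$$

Then $f_0$ is increasing, bounded and Lipschitz, and $4f_0''-\kappa f_0'=-1$. Choose $c_1\le1$ with $c_1\sup f_0\le\frac12$, and choose $A\ge2\sup_{z\ge0}(z-\kappa(z))$. The function $f=z+Af_0$ satisfies $z\le f\le C_1z$ and

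$$
4f''-\kappa f'=-\kappa-A\le-c_1f .
$$

Hence $\mathbb Ef(Z_s)\le e^{-c_1s}\,\mathbb Ef(Z_0)$. ∎

Comparing with the constant field $k$, we obtain

$$
h\ge k\text{ on }[0,s]\quad\Longrightarrow\quad m(s)\ge g(k)-C_1e^{-c_1s}\,\mathbf d_1(\operatorname{Law}\theta_0,\pi_k). \tag{3.4}
$$

The symmetric upper bound holds when $h\le k$.

Let $f_k(s,\theta)$ be the mean at time $s$ of the solution with constant field $k$ started at $\theta$. Its derivative in $\theta$ is

$$
D_k(s,\theta)=\mathbb E\exp\Big(-\int_0^s\psi''(\theta_r)\,dr\Big).
$$

This function is jointly continuous in $(k,s,\theta)$, and $0<D_k\le C_1e^{-c_1s}$ by Lemma 3.1. For the stationary process, reversibility and an integration by parts give

$$
\frac d{ds}\operatorname{Cov}(\theta_0,\theta_s)=\pi_k\big((k-\psi')f_k(s,\cdot)\big)=-\pi_k\big(D_k(s,\cdot)\big).
$$

The covariance decays exponentially, so

$$
\tau(k)=\int_0^\infty s\,\pi_k\big(D_k(s,\cdot)\big)\,ds. \tag{3.5}
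$$

In particular $\tau$ is continuous and positive.

From now on we set

$$
\ell=\lceil\ln^2\varepsilon\rceil,
$$

so that $e^{-c\ell}=o(\varepsilon)$ for every $c>0$.

**Lemma 3.2.** *Suppose that $\mathbb E\theta_0^2\le R$, and that $|h|\le R$, $|h'|\le R\varepsilon$ and $|h''|\le R\varepsilon^2$ on $[0,\ell]$. Then*
$$
m(\ell)=g(h(\ell))-\tau(h(\ell))\,h'(\ell)+o(\varepsilon),
$$
*where the remainder depends only on $R$ and $\psi$.*

*Proof.* Let $k=h(\ell)$. Itô's formula for $f_k(\ell-r,\theta_r)$ gives

$$
m(\ell)=\mathbb Ef_k(\ell,\theta_0)+\int_0^\ell\big(h(\ell-s)-k\big)\,\mathbb ED_k(s,\theta_{\ell-s})\,ds .
$$

The first term is $g(k)+O(e^{-c_1\ell})$. Since $h(\ell-s)-k=-sh'(\ell)+O(\varepsilon^2s^2)$, the second term is

$$
-h'(\ell)\int_0^\ell s\,\mathbb ED_k(s,\theta_{\ell-s})\,ds+O(\varepsilon^2).
$$

Fix $s$ and $S$. On the interval $[\ell-s-S,\ell-s]$, compare $\theta$ with the process in the constant field $k$. By (3.2) and Lemma 3.1,

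$$
\mathbf d_1(\operatorname{Law}\theta_{\ell-s},\pi_k)\le Ce^{-c_1S}+Re^{C_0S}S(S+s)\,\varepsilon .
$$

Letting $\varepsilon\to0$ and then $S\to\infty$, we see that the left-hand side tends to zero, uniformly over the allowed data. Since $D_k(s,\theta)$ is bounded and continuous in $(k,\theta)$, it follows that $\mathbb ED_k(s,\theta_{\ell-s})-\pi_k(D_k(s,\cdot))\to0$, uniformly in the same sense. Dominated convergence and (3.5) finish the proof. ∎

### 3.2 Formal derivation of the interface equation

Near a moving interface $\{\varphi=0\}$, we look for a field of the form

$$
h\approx\Phi(z,\nabla\varphi)+\varepsilon\Psi(z),\qquad z=\varphi/\varepsilon .
$$

Lemma 3.2 suggests that $m\approx g(h)-\varepsilon^2\tau(h)h_t$. We insert this into $(P^\varepsilon)$ and write $p=\nabla\varphi$, $X=D^2\varphi$. The terms of order one give (1.1). The terms of order $\varepsilon$ give $L_p\Psi=G$, where

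$$
G(z)=b+\int J(y)\Big[\tfrac12(Xy\cdot y)M_z+Xy\cdot M_p-\varphi_t\,\tau(\Phi)\Phi_z\Big](z+p\cdot y)\,dy. \tag{3.6}
$$

By (2.2), (1.3) and $K_p*M_z=\Phi_z$, we have the exact identity

$$
\int GM_z\,dz=\frac{F(p,X)-\varphi_t}{\mu(p)}. \tag{3.7}
$$

By Lemma 2.1, the equation for $\Psi$ is therefore solvable exactly when $\varphi$ satisfies (1.4). Only (3.6) and (3.7) will be used below.

## 4. Two comparison principles

### 4.1 A perturbed mean-field problem

We regard functions on $\mathbb T^d$ as periodic functions on $\mathbb R^d$, and we let $\varepsilon$ tend to zero along a sequence. To treat both parts of Theorem 1.2 at once, we consider

$$
h^\varepsilon(x,t)=\varepsilon b_\varepsilon+\int m^\varepsilon(x+\varepsilon y,t)\,\nu_\varepsilon(dy). \tag{4.1}
$$

Here $m^\varepsilon(x,\varepsilon^2s)$ is the mean of the solution of (3.1) with field $s\mapsto h^\varepsilon(x,\varepsilon^2s)$ and initial law $\rho_0(x)$. We denote the law of this solution by $\rho^\varepsilon(x,\varepsilon^2s)$. We assume that $b_\varepsilon\to b$, and that $\nu_\varepsilon$ is a nonnegative measure on the unit ball $B_1$ with

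$$
\Big|\int f\,d\nu_\varepsilon-\int fJ\,dy\Big|\le o(\varepsilon)\,\|f\|_{C^{d+1}(\overline B_1)}. \tag{4.2}
$$

Problem $(P^\varepsilon)$ is the case $\nu_\varepsilon=J\,dy$, $b_\varepsilon=b$, and we understand its solution in this sense.

**Lemma 4.1.** *Problem (4.1) has a unique solution that is Borel in $x$, continuous in $t$ and bounded on bounded time intervals. There are constants $R>|h_\pm|$ and $R'$, independent of $\varepsilon$, such that*
$$
|h^\varepsilon|\le R,\qquad |h^\varepsilon(x,t)-h^\varepsilon(x,t')|\le R'\varepsilon^{-2}|t-t'| .
$$
*Every moment of $\rho^\varepsilon(x,t)$ is bounded uniformly in $x$, $t$ and $\varepsilon$.*

*Proof.* Existence and uniqueness follow from (3.2) by Picard iteration. For fixed $\varepsilon$, the solution is locally Lipschitz in $t$, uniformly in $x$.

By (A1), $\pi_{\pm R}(|\theta|)=o(R)$ as $R\to\infty$. If $|h^\varepsilon|\le R$ up to time $t$, then (3.4) and its symmetric version give $|m^\varepsilon(\cdot,t)|=o(R)$. Hence $|h^\varepsilon(\cdot,t)|\le R/2$ when $R$ is large. The same bound holds at $t=0$, so $|h^\varepsilon|\le R$ for all times by continuity. The other statements follow from Section 3.1. ∎

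### 4.2 Comparison of fields

For a smooth function $w(x,t)$ we set

$$
\mathcal S^\varepsilon w(x,t)=\varepsilon b+\int\big[g(w)-\varepsilon^2\tau(w)w_t\big](x+\varepsilon y,t)\,\nu_\varepsilon(dy)-w(x,t).
$$

Let $D=\overline B\times[t_1,t_2]$, where $B$ is a ball and $t_1\ge\varepsilon^2\ell$. Let $D^\varepsilon$ be the product of the closed $\varepsilon$-neighborhood of $B$ with $[t_1-\varepsilon^2\ell,t_2]$. We call $D^\varepsilon\setminus(\overline B\times(t_1,t_2])$ the *boundary layer* of $D$.

**Proposition 4.2.** *Given $c,C>0$, the following holds for small $\varepsilon$, uniformly in $D$. Suppose that*
$$
|w|+\varepsilon|w_t|+\varepsilon^2|w_{tt}|\le C\ \text{ in }D^\varepsilon,\qquad \mathcal S^\varepsilon w\ge c\varepsilon\ \text{ in }D,
$$
*and that $w\le h^\varepsilon$ in the boundary layer. Then $w\le h^\varepsilon$ in $D$.*

*Proof.* Let $t^*\in[t_1,t_2]$ be the largest time such that $w\le h^\varepsilon$ on $\overline B\times[t_1,t^*]$. Let $x\in\overline B$ and $|y|\le1$. At the point $x+\varepsilon y$ we have $w\le h^\varepsilon$ throughout $[t^*-\varepsilon^2\ell,t^*]$.

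Compare the spin at this point with the spin driven by $w$, started from the same value at time $t^*-\varepsilon^2\ell$. Lemma 3.2 gives

$$
m^\varepsilon(x+\varepsilon y,t^*)\ge\big[g(w)-\varepsilon^2\tau(w)w_t\big](x+\varepsilon y,t^*)-o(\varepsilon).
$$

By (4.1), $h^\varepsilon(x,t^*)\ge w(x,t^*)+c\varepsilon/2$ on $\overline B$. Both functions are Lipschitz in $t$, uniformly in $x$. Hence $t^*=t_2$. ∎

### 4.3 Comparison of the spin system with independent spins

We work in the setting of Theorem 1.2 (ii). With $\delta=(d-a(d+2))/2>0$, we have

$$
\gamma^{d/2}\le\varepsilon N^{-\delta}. \tag{4.3}
$$

Let $\nu_\varepsilon=\sum_i\gamma^dJ(\gamma i)\,\delta_{\gamma i}$. By the Poisson summation formula applied to $fJ$, the left-hand side of (4.2) is at most $C\gamma^{d+1}\|f\|_{C^{d+1}}$. So (4.2) holds.

Let $h^\uparrow,m^\uparrow$ solve (4.1) with this measure and $b_\varepsilon=b+N^{-\delta/2}$. Let $h^\downarrow,m^\downarrow$ solve it with $b_\varepsilon=b-N^{-\delta/2}$. For $x\in\Lambda_N$, let $\theta^\uparrow(x)$ and $\theta^\downarrow(x)$ solve the first equation of $(S^N)$ with $H$ replaced by $h^\uparrow$ and $h^\downarrow$, using the same Brownian motion and initial value as $\theta(x)$.

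**Proposition 4.3.** *For every $T$ and $q$, with probability $1-O(N^{-q})$ we have*
$$
\theta^\downarrow\le\theta\le\theta^\uparrow\quad\text{and}\quad h^\downarrow\le H\le h^\uparrow\qquad\text{on }\Lambda_N\times[0,T].
$$

*Proof.* We prove the upper bounds; the lower bounds are symmetric. The processes $\theta^\uparrow(x)$ are independent, with means $m^\uparrow(x,\cdot)$. Set

$$
Y(x,s)=\sum_i\gamma^dJ(\gamma i)\,\big(\theta^\uparrow-m^\uparrow\big)(x+i/N,\varepsilon^2s).
$$

The squares of the weights sum to $O(\gamma^d)$. The Marcinkiewicz–Zygmund inequality, Lemma 4.1 and (3.3) give, for every $q'\ge2$ and $|s-s'|\le1$,

$$
\|Y(x,s)\|_{L^{q'}}\le C\gamma^{d/2},\qquad\|Y(x,s)-Y(x,s')\|_{L^{q'}}\le C\gamma^{d/2}|s-s'|^{1/2}.
$$

For $q'>2$, Kolmogorov's criterion shows that the supremum of $|Y(x,\cdot)|$ over a unit interval has $L^{q'}$ norm $O(\gamma^{d/2})$. There are $O(N^{d+2})$ pairs consisting of a site and a unit interval. By (4.3) and Markov's inequality,

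$$
|Y|\le\varepsilon N^{-\delta/2}\quad\text{on }\Lambda_N\times[0,T/\varepsilon^2],
$$

except with probability $O(N^{d+2-q'\delta/2})$. We choose $q'$ large.

On this event,

$$
\varepsilon b+\sum_i\gamma^dJ(\gamma i)\,\theta^\uparrow_t(x+i/N)\le h^\uparrow(x,t). \tag{4.4}
$$

The difference $v=\theta^\uparrow-\theta$ is $C^1$ in time and vanishes at $t=0$. By (4.4) it satisfies

$$
\varepsilon^2\partial_tv(x)\ge\sum_i\gamma^dJ(\gamma i)\,v(x+i/N)-c(x,t)\,v(x),
$$

where $c$ is bounded along each path. This finite linear system is cooperative, so $v\ge0$. Then (4.4) gives $H\le h^\uparrow$. ∎

## 5. Generation of the interface

In Sections 5 and 6, $h^\varepsilon$ is the solution of (4.1). We set

$$
b_\pm=\frac b{1-\beta g'(h_\pm)} .
$$

We first show that a rough bound on the field improves by itself to an accuracy $o(\varepsilon)$.

**Lemma 5.1.** *Uniformly in $x$ and in $t\ge\varepsilon^2\ell^2$,*
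$$
h_-+\varepsilon b_--o(\varepsilon)\le h^\varepsilon(x,t)\le h_++\varepsilon b_++o(\varepsilon). \tag{5.1}
$$
*If in addition $h^\varepsilon\ge k$ on $\overline B(x,\varepsilon\ell)\times[t-\varepsilon^2\ell^2,t]$ for a fixed $k>h_*$, then*
$$
h^\varepsilon(x,t)\ge h_++\varepsilon b_+-o(\varepsilon). \tag{5.2}
$$

*Proof.* Suppose that $|k'|\le R$ and that $h^\varepsilon\ge k'$ on $\overline B(x,\varepsilon)\times[t-\varepsilon^2\ell,t]$. By (3.4), (4.1) and (4.2),

$$
h^\varepsilon(x,t)\ge T_\varepsilon(k'):=\beta g(k')+\varepsilon b-\delta_\varepsilon,
$$

where $\delta_\varepsilon=o(\varepsilon)$ does not depend on $k'$, $x$ or $t$. For small $\varepsilon$, the map $T_\varepsilon$ sends $[-R,R]$ into itself. Under the hypothesis of (5.2), we apply this step $\ell$ times on shrinking cylinders and get $h^\varepsilon(x,t)\ge T_\varepsilon^\ell(k)$.

The iterates of $\beta g$ starting from $k>h_*$ converge to $h_+$. So after a bounded number of steps, the iterates of $T_\varepsilon$ enter a fixed neighborhood of $h_+$ on which $T_\varepsilon$ is a uniform contraction. Its fixed point there is $h_++\varepsilon b_++o(\varepsilon)$. This proves (5.2).

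Starting instead from $k'=-R$ gives the lower bound in (5.1). The upper bound is symmetric. ∎

**Proposition 5.2.** *Let $E_0$ be a compact subset of $\{u_0>0\}$. Then (5.2) holds uniformly on $E_0\times[2\varepsilon^2\ell^2,3\varepsilon^2\ell^2]$.*

*Proof.* It suffices to work near one point $x_0\in E_0$. Let $\bar h(s)$ be the field of the spatially constant solution starting from $\rho_0(x_0)$. By (A4), $\bar h(s)\to h_+$. Define

$$
\Delta(s)=\limsup_{\varepsilon\to0,\ x\to x_0}|h^\varepsilon(x,\varepsilon^2s)-\bar h(s)| .
$$

By (A4), $\mathbf d_1(\rho_0(x),\rho_0(x_0))\to0$ as $x\to x_0$. Hence (3.2), (4.1) and Fatou's lemma give

$$
\Delta(s)\le\beta e^{C_0s}\int_0^s\Delta .
$$

So $\Delta=0$. By the Lipschitz bound of Lemma 4.1, the convergence is uniform for bounded $s$.

Next we show that the field stays above $h_*$ for a long time. Fix $k\in(h_*,h_+)$ and set $3\eta=\beta g(k)-k>0$. By (3.4), there is $S_0$ such that, for small $\varepsilon$,

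$$
h^\varepsilon\ge k\text{ on }\overline B(x,\varepsilon)\times[t-\varepsilon^2S_0,t]\quad\Longrightarrow\quad h^\varepsilon(x,t)\ge k+\eta .
$$

In that case $h^\varepsilon(x,\cdot)\ge k$ up to time $t+\varepsilon^2\eta/R'$.

Choose $S$ such that $\bar h>k$ on $[S,S+S_0]$. By the first step, there is $r>0$ such that, for small $\varepsilon$,

$$
h^\varepsilon\ge k\quad\text{on }\overline B(x_0,3r)\times[\varepsilon^2S,\varepsilon^2(S+S_0)].
$$

By induction on $j$,

$$
h^\varepsilon\ge k\quad\text{on }\overline B(x_0,3r-j\varepsilon)\times\big[\varepsilon^2S,\ \varepsilon^2(S+S_0+j\eta/R')\big].
$$

Taking $j=\lfloor r/\varepsilon\rfloor$, we get $h^\varepsilon\ge k$ on $\overline B(x_0,2r)\times[\varepsilon^2S,c\varepsilon]$ for some $c>0$. Lemma 5.1 now gives the claim on $\overline B(x_0,r)$. ∎

**Remark 5.3.** If $k>h_*$, then $\pi_k$ is attracted by $h_+$. To see this, choose $k'\le k$ in $(h_*,h_+)$. As long as $\bar h\ge k'$, comparison with the stationary process of law $\pi_{k'}$ gives $\bar h\ge\beta g(k')>k'$. So $\bar h>k'$ for all times. By (3.4), the numbers $l=\liminf\bar h$ and $l'=\limsup\bar h$ satisfy $l\ge\beta g(l)$ and $l'\le\beta g(l')$. Hence $l=l'=h_+$. The case $k<h_*$ is symmetric.

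## 6. Motion of the interface

Let $D=\overline B\times[t_1,t_2]$ with $t_1\ge0$. We call a smooth function $\varphi$ a *strict subflow* in $D$ if

$$
\nabla\varphi\ne0\quad\text{and}\quad\varphi_t<F(\nabla\varphi,D^2\varphi)\qquad\text{on }D\cap\{\varphi=0\}. \tag{6.1}
$$

### 6.1 Construction of subsolutions

**Lemma 6.1.** *Let $\varphi$ be a strict subflow in $D$. There are constants $c,C>0$, a compact neighborhood $D'$ of $D$, and smooth functions $w^\varepsilon$ on $D'$ with the following properties for small $\varepsilon$.*

*(a) $|w^\varepsilon|+\varepsilon|w^\varepsilon_t|+\varepsilon^2|w^\varepsilon_{tt}|\le C$ in $D'$, and $\mathcal S^\varepsilon w^\varepsilon\ge c\varepsilon$ in $D$.*

*(b) $w^\varepsilon\le h_++\varepsilon(b_+-c)$ in $D'$.*

*(c) For each $\delta>0$, we have $w^\varepsilon\to h_+$ uniformly on $D'\cap\{\varphi\ge\delta\}$. For $\varepsilon$ small depending on $\delta$, we have $w^\varepsilon\le h_-+\varepsilon(b_--c)$ on $D'\cap\{\varphi\le-\delta\}$.*

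*Proof.* Choose $D'$ and $\delta_0>0$ such that the two conditions in (6.1) hold on $\Sigma=D'\cap\{|\varphi|\le2\delta_0\}$.

*The corrector.* For $\omega=(x,t)\in\Sigma$, let $G_\omega$ be the function (3.6) formed with the derivatives of $\varphi$ at $\omega$, and let $p=\nabla\varphi(\omega)$. By (3.7),

$$
c_\omega:=\frac1{m_+-m_-}\int G_\omega M_z\,dz>0 .
$$

By Lemma 2.1, there is $\Psi_\omega\in\mathcal C$ with $L_p\Psi_\omega=G_\omega-c_\omega$. This equation shows that $\Psi_\omega$ is smooth with bounded derivatives; note that the term of $G_\omega$ containing $\tau$ is a convolution with $K_p$. It also gives

$$
\Psi_\omega(\pm\infty)=\frac{b-c_\omega}{1-\beta g'(h_\pm)}<b_\pm .
$$

The function $G_\omega$ and the operator $L_p$ depend continuously on $\omega$ in the supremum and operator norms. So $G_{\omega'}-L_{\nabla\varphi(\omega')}\Psi_\omega\ge c_\omega/2$ for all $\omega'\in\Sigma$ in an open neighborhood of $\omega$.

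Cover $\Sigma$ by finitely many such neighborhoods $U_1,\dots,U_n$, with correctors $\Psi_1,\dots,\Psi_n$. Let $U_0=\{|\varphi|>2\delta_0\}$, and let $\Psi_0$ be a smooth function equal to $b_\pm-1$ for $\pm z\ge1$. Take a smooth partition of unity $(\eta_j)$ on $D'$ subordinate to $(U_j)$, and set

$$
\Psi(z,\omega)=\sum_j\eta_j(\omega)\Psi_j(z).
$$

Then, for some $c'>0$,

$$
G_\omega-L_p\Psi(\cdot,\omega)\ge c'\quad(\omega\in\Sigma),\qquad\Psi(\pm\infty,\omega)\le b_\pm-c'\quad(\omega\in D'). \tag{6.2}
$$

The limits as $z\to\pm\infty$ are uniform in $\omega$.

*The barrier.* Let $\zeta$ be a smooth function with values in $[0,1]$, equal to one on $[-\delta_0,\delta_0]$ and supported in $(-2\delta_0,2\delta_0)$. Where $\pm\varphi\ge0$, we set

$$
w^\varepsilon=h_\pm+\zeta(\varphi)\Big[\Phi\Big(\frac\varphi\varepsilon,\nabla\varphi\Big)-h_\pm\Big]+\varepsilon\Psi\Big(\frac\varphi\varepsilon,x,t\Big).
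$$

The two expressions agree near $\{\varphi=0\}$, so $w^\varepsilon$ is smooth. The bounds on $w^\varepsilon$, $w^\varepsilon_t$ and $w^\varepsilon_{tt}$ in (a), and property (c), follow from Lemma 2.1 and (6.2).

For (b), choose $z_1>0$ such that $\Psi\le b_+-c'/2$ for $z\ge z_1$. Where $\varphi\ge\varepsilon z_1$, we use $\Phi<h_+$. Where $\varphi\le\varepsilon z_1$, the function $w^\varepsilon$ stays below $h_+$ by a fixed positive amount.

*Estimate near the interface.* Let $\omega=(x,t)\in D$ with $|\varphi(\omega)|\le\delta_0/2$. Put $z=\varphi/\varepsilon$, $p=\nabla\varphi$ and $X=D^2\varphi$, all evaluated at $\omega$. For $|y|\le1$,

$$
\frac{\varphi(x+\varepsilon y,t)}\varepsilon=z+p\cdot y+\frac\varepsilon2Xy\cdot y+O(\varepsilon^2),\qquad\nabla\varphi(x+\varepsilon y,t)=p+\varepsilon Xy+O(\varepsilon^2).
$$

Hence, at the point $(x+\varepsilon y,t)$ and uniformly in $z$,

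$$
\begin{aligned}
g(w^\varepsilon)&=\Big[M+\varepsilon\Big(\tfrac12(Xy\cdot y)M_z+Xy\cdot M_p+g'(\Phi)\Psi\Big)\Big](z+p\cdot y)+O(\varepsilon^2),\\
\varepsilon^2\tau(w^\varepsilon)w^\varepsilon_t&=\varepsilon\,\varphi_t(\omega)\,\big[\tau(\Phi)\Phi_z\big](z+p\cdot y)+o(\varepsilon).
\end{aligned}
$$

In $\mathcal S^\varepsilon w^\varepsilon$ we may replace $\nu_\varepsilon$ by $J\,dy$ at a cost $o(\varepsilon)$. For the first line, this follows from (4.2), because $y\mapsto g(w^\varepsilon(x+\varepsilon y,t))$ is bounded in $C^{d+1}$. For the second line, it follows from the weak convergence of $\nu_\varepsilon$, because the brackets form a bounded equicontinuous family of functions of $y$.

Using (1.1) and (6.2), we conclude that

$$
\mathcal S^\varepsilon w^\varepsilon(\omega)=\varepsilon\big[G_\omega-L_p\Psi(\cdot,\omega)\big](z)+o(\varepsilon)\ge c'\varepsilon/2 .
$$

*Estimate away from the interface.* Let $\pm\varphi(\omega)\ge\delta_0/2$. At the points $(x+\varepsilon y,t)$ we have $w^\varepsilon=h_\pm+\varepsilon\Psi(\pm\infty,\omega)+o(\varepsilon)$ and $\varepsilon^2w_t^\varepsilon=O(\varepsilon^2)$. The mass of $\nu_\varepsilon$ is $\beta+o(\varepsilon)$. Therefore

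$$
\mathcal S^\varepsilon w^\varepsilon(\omega)=\varepsilon\big(1-\beta g'(h_\pm)\big)\big(b_\pm-\Psi(\pm\infty,\omega)\big)+o(\varepsilon).
$$

By (6.2), this is at least $c\varepsilon$ when $c$ is small enough. ∎

### 6.2 Propagation of the plus phase

Let $O$ be the set of points $(x,t)$ with $t>0$ that have a neighborhood on which $h^\varepsilon\ge k$, for some fixed $k>h_*$ and all small $\varepsilon$. This set is open. By Lemma 5.1, the estimate (5.2) holds uniformly on its compact subsets. We write $\partial_pD$ for the parabolic boundary of $D$.

**Proposition 6.2.** *Let $\varphi$ be a strict subflow in $D$. Assume one of the following.*

*(i) $t_1>0$ and $\{\varphi\ge0\}\cap\partial_pD\subset O$.*

*(ii) $t_1=0$, $\varphi<0$ on $\partial B\times[0,t_2]$, and $u_0>0$ on $\{x\in\overline B:\varphi(x,0)\ge0\}$.*

*Then $\{\varphi>0\}\cap\big(B\times(t_1,t_2)\big)\subset O$.*

*Proof.* Let $w^\varepsilon$ be given by Lemma 6.1. In case (i), there is $\delta>0$ such that the set

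$$
\{\varphi\ge-\delta\}\cap\{\operatorname{dist}(\cdot,\partial_pD)\le\delta\}
$$

is a compact subset of $O$. At points of the boundary layer where $\varphi\ge-\delta$, we get $w^\varepsilon\le h^\varepsilon$ from (b) and (5.2). At the other points of the boundary layer, we get it from (c) and (5.1). Proposition 4.2 then gives $w^\varepsilon\le h^\varepsilon$ in $D$, and (c) gives the conclusion.

In case (ii), we apply the same argument on $\overline B\times[3\varepsilon^2\ell^2,t_2]$. For small $\delta$, the points of its boundary layer where $\varphi\ge-\delta$ lie in $E_0\times[2\varepsilon^2\ell^2,3\varepsilon^2\ell^2]$, for a fixed compact set $E_0\subset\{u_0>0\}$. There (5.2) holds by Proposition 5.2. ∎

**Corollary 6.3.** *There is $A>0$ with the following property. Let $0<r\le1$. Suppose that $\overline B(x_0,r)\times\{t_1\}\subset O$, or that $t_1=0$ and $u_0>0$ on $\overline B(x_0,r)$. Then*
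$$
B(x_0,r/2)\times\big(t_1,\,t_1+r^2/(2A)\big)\subset O .
$$

*Proof.* By homogeneity, $F(p,-2I)$ is bounded for $0<|p|\le2$. So, for large $A$, the function

$$
\varphi=r^2-|x-x_0|^2-A(t-t_1)
$$

is a strict subflow in $\overline B(x_0,2r)\times[t_1,t_1+r^2/(2A)]$. We apply Proposition 6.2. ∎

## 7. Proof of Theorem 1.2 and Corollary 1.3

Let $\chi$ be the indicator function of $O\cup(\{u_0>0\}\times\{0\})$. By Corollary 6.3, $\chi$ is lower semicontinuous on $\{t\ge0\}$. The first three steps show that it is a viscosity supersolution of (1.4).

*Step 1: test functions with nonzero gradient.* Let $\chi-\varphi$ have a local minimum at $(x_0,t_0)$, with $t_0>0$ and $\nabla\varphi(x_0,t_0)\neq0$. We claim that $\varphi_t\ge F(\nabla\varphi,D^2\varphi)$ at this point.

The point is not in $O$, since $\chi$ is locally constant in $O$. We may assume that the minimum is strict and that $\varphi(x_0,t_0)=0$. Then every other nearby point with $\varphi\ge0$ lies in $O$.

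Suppose that $\varphi_t<F$ at $(x_0,t_0)$, and let $D$ be a small cylinder centered there. Then $\varphi+\delta$ is a strict subflow in $D$ for every $\delta$. Since $\varphi<0$ on the compact set $\partial_pD\setminus O$, hypothesis (i) of Proposition 6.2 holds for $\varphi+\delta$ when $\delta>0$ is small. Hence $(x_0,t_0)\in O$, a contradiction.

*Step 2: quartic test functions.* Let $\chi-\big(f(t)-n|x-x_0|^4\big)$ have a local minimum at $(x_0,t_0)$, with $t_0>0$. We claim that $f'(t_0)\ge0$.

This is clear if the point is in $O$. Otherwise we may assume that $f(t_0)=0$. Suppose that $f'(t_0)<0$. For small $s>0$, the test function is then positive on $\overline B(x_0,2\sqrt{As})\times\{t_0-s\}$, so this set lies in $O$. Corollary 6.3 gives $(x_0,t_0)\in O$, a contradiction.

*Step 3: general test functions.* We use the reduction of Barles and Georgelin [BG]. Let $\chi-\varphi$ have a strict local minimum at $(x_0,t_0)$, with $t_0>0$. The function

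$$
\chi(x,t)-\varphi(y,t)+n|x-y|^4
$$

has local minimum points $(x_n,y_n,t_n)$ converging to $(x_0,x_0,t_0)$. Let $F_*$ be the lower semicontinuous envelope of $F$.

If $x_n\ne y_n$, then $\nabla\varphi(y_n,t_n)\ne0$. Step 1, applied to $\varphi(x-x_n+y_n,t)$, gives $\varphi_t\ge F(\nabla\varphi,D^2\varphi)$ at $(y_n,t_n)$.

If $x_n=y_n$, then $\nabla\varphi=0$ and $D^2\varphi\le0$ at $(y_n,t_n)$. Step 2 gives $\varphi_t\ge0\ge F_*(0,D^2\varphi)$ at that point.

Letting $n\to\infty$, we obtain $\varphi_t\ge F_*(\nabla\varphi,D^2\varphi)$ at $(x_0,t_0)$. Thus $\chi$ is a supersolution.

*Step 4: convergence for Problem (4.1).* The function $\min(1,\max(u,0))$ solves (1.4) and lies below $\chi$ at $t=0$. By comparison it lies below $\chi$ for all times. Hence $Q^+\subset O$. By (5.1) and (5.2),

$$
h^\varepsilon=h_++\varepsilon b_++o(\varepsilon)\qquad\text{locally uniformly in }Q^+. \tag{7.1}
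$$

Let $E\subset Q^+$ be compact and let $(x,t)\in E$. During $[t-\varepsilon^2\ell,t]$, the spin at $x$ lies between the processes with constant fields $h_+\pm C\varepsilon$ started from the same value. The measures $\pi_k$ are stochastically ordered, so $\mathbf d_1(\pi_k,\pi_{k'})=|g(k)-g(k')|$. Lemma 3.1 now gives

$$
\mathbf d_1\big(\rho^\varepsilon(x,t),\pi_{h_+}\big)=O(\varepsilon)\qquad\text{on }E. \tag{7.2}
$$

The substitution $\theta\to-\theta$, $b\to-b$, $u_0\to-u_0$ preserves (A1)–(A4), leaves $\sigma$ and $\mu$ unchanged, and exchanges $Q^+$ and $Q^-$. So the analogues of (7.1) and (7.2) hold in $Q^-$. Taking $\nu_\varepsilon=J\,dy$ and $b_\varepsilon=b$ proves part (i) of Theorem 1.2.

*Step 5: the spin system.* Step 4 applies to both fields $h^\uparrow$ and $h^\downarrow$ of Section 4.3, and the limit equation (1.4) is the same for both. Hence both equal $h_\pm+O(\varepsilon)$ on $E$. Proposition 4.3 now gives part (ii). ∎

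*Proof of Corollary 1.3.* Let $\mathcal E$ be the event of Proposition 4.3, with $T$ larger than all times occurring in $E$. At each point $(x_i^N,t_N)$, the moment bounds of Lemma 4.1 and (7.2) give

$$
\mathbb E\big[|\theta-\theta^\downarrow|\,\mathbf 1_{\mathcal E}\big]\le\mathbb E\big[(\theta^\uparrow-\theta^\downarrow)\,\mathbf 1_{\mathcal E}\big]\le m^\uparrow-m^\downarrow+C\,\mathbb P(\mathcal E^c)^{1/2}\longrightarrow0 .
$$

So $\theta-\theta^\downarrow\to0$ in probability at these points. The variables $\theta^\downarrow_{t_N}(x_i^N)$ are independent, and by (7.2) the law of each tends to $\pi_{h_\pm}$. ∎

## References

[AGHMS] M. Alfaro, H. Garcke, D. Hilhorst, H. Matano, R. Schätzle, *Motion by anisotropic mean curvature as sharp interface limit of an inhomogeneous and anisotropic Allen–Cahn equation*, Proc. Roy. Soc. Edinburgh A 140 (2010).

[BG] G. Barles, C. Georgelin, *A simple proof of convergence for an approximation scheme for computing motions by mean curvature*, SIAM J. Numer. Anal. 32 (1995).

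[BS] G. Barles, P. E. Souganidis, *A new approach to front propagation problems: theory and applications*, Arch. Rational Mech. Anal. 141 (1998).

[BBP] G. Bellettini, P. Buttà, E. Presutti, *Sharp interface limits for non-local anisotropic interactions*, Arch. Rational Mech. Anal. 159 (2001).

[BIM] A. Bovier, D. Ioffe, P. Müller, *The hydrodynamic limit for local mean-field dynamics with unbounded spins*, arXiv:1805.00641.

[Bu] P. Buttà, *On the validity of an Einstein relation in models of interface dynamics*, J. Stat. Phys. 72 (1993).

[C1] X. Chen, *Generation and propagation of interfaces in reaction-diffusion equations*, J. Differential Equations 96 (1992).

[C2] X. Chen, *Existence, uniqueness, and asymptotic stability of traveling waves in nonlocal evolution equations*, Adv. Differential Equations 2 (1997).

[CGG] Y.-G. Chen, Y. Giga, S. Goto, *Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations*, J. Differential Geom. 33 (1991).

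[DOPT1] A. De Masi, E. Orlandi, E. Presutti, L. Triolo, *Motion by curvature by scaling nonlocal evolution equations*, J. Stat. Phys. 73 (1993).

[DOPT2] A. De Masi, E. Orlandi, E. Presutti, L. Triolo, *Glauber evolution with Kac potentials I*, Nonlinearity 7 (1994).

[Eb] A. Eberle, *Reflection couplings and contraction rates for diffusions*, Probab. Theory Related Fields 166 (2016).

[EMN] R. S. Ellis, J. L. Monroe, C. M. Newman, *The GHS and other correlation inequalities for a class of even ferromagnets*, Comm. Math. Phys. 46 (1976).

[EM] G. B. Ermentrout, J. B. McLeod, *Existence and uniqueness of travelling waves for a neural network*, Proc. Roy. Soc. Edinburgh A 123 (1993).

[FMST] T. Funaki, P. van Meurs, S. Sethuraman, K. Tsunoda, *Motion by mean curvature from Glauber–Kawasaki dynamics with speed change*, arXiv:2202.13286.

[FS] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model*, Comm. Math. Phys. 185 (1997).

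[G] Y. Giga, *Surface Evolution Equations: A Level Set Approach*, Birkhäuser, 2006.

[GGIS] Y. Giga, S. Goto, H. Ishii, M.-H. Sato, *Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains*, Indiana Univ. Math. J. 40 (1991).

[HD] X. Huang, R. Durrett, *Motion by mean curvature in interacting particle systems*, arXiv:2006.03090.

[HL] T. Hughes, J. Lin, *Generalized front propagation for spatial stochastic population models*, arXiv:2408.02817.

[KS1] M. A. Katsoulakis, P. E. Souganidis, *Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics*, Comm. Math. Phys. 169 (1995).

[KS2] M. A. Katsoulakis, P. E. Souganidis, *Stochastic Ising models and anisotropic front propagation*, J. Stat. Phys. 87 (1997).

[S] H. Spohn, *Interface motion in models with stochastic dynamics*, J. Stat. Phys. 71 (1993).
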